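\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cF{\mathcal{F}}
\newcommand\dist{\operatorname{dist}}
\newcommand\osc{\operatornamewithlimits{osc}}

\begin{document}

\title[Planar diffusions and drift in $L_\infty(L_d)$]
{Nonuniqueness for planar diffusions and for equations with drift in $L_\infty(L_d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Weak uniqueness, martingale problem, singular drift, parabolic equations with measurable coefficients}
\subjclass[2020]{60H10, 60J60, 35K10}

\begin{abstract}
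We construct a bounded, uniformly nondegenerate diffusion coefficient $\sigma(t,x)$ in the plane for which It\^o's equation has solutions with different laws. The example exists in every dimension $d\ge2$, is smooth for $x\ne0$, and has $D\sigma\in L_\infty(L_d)$. It determines all $p,q$ for which $D\sigma\in L_q(L_p)$ implies weak uniqueness. For unit diffusion and any $d\ge1$ we show that both weak uniqueness and weak existence can fail if the drift is in $L_\infty(L_d)$, the endpoint of the Ladyzhenskaya--Prodi--Serrin range. The corresponding parabolic problems are ill posed in Sobolev classes, unlike elliptic problems with $L_d$-drift.
\end{abstract}

\maketitle

\section{Introduction and main results}

This article is devoted to the It\^o equation
\begin{equation}\label{sde}
dX_t=\sigma(t,X_t)\,dw_t+b(t,X_t)\,dt,\quad t\in[0,1],
\end{equation}
in $\bR^d$ and to the associated Cauchy problem
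\begin{equation}\label{pde}
\partial_tu+\tfrac12a^{ij}D_{ij}u+b^iD_iu=0,\quad u(1,\cdot)=f,
\end{equation}
where $a=\sigma\sigma^*$. The coefficients are Borel, and $a$ is bounded and uniformly positive definite. A \emph{solution} of \eqref{sde} is a continuous adapted process, on some filtered probability space carrying a $d$-dimensional Wiener process $w$, such that $\int_0^1|b(t,X_t)|\,dt<\infty$ and \eqref{sde} holds (a.s.). \emph{Weak uniqueness} means that solutions with the same starting point have the same law. For $p,q\in[1,\infty]$, the norm in $L_q(L_p)$ is the $L_p(\bR^d)$-norm in $x$ followed by the $L_q$-norm in $t$.

For coefficients independent of $t$, the space $L_d$ is critical for $b$ and $D\sigma$, and no smallness is needed in it. Krylov \cite{Kr20} proved that the elliptic Dirichlet problem with $b\in L_d$ is uniquely solvable in $W^2_{p,\rm loc}$, for $p<d$ close to $d$, if $a$ has small mean oscillation. His existence theorem also covers fully nonlinear equations. In \cite{Kr21a} he obtained unique strong solutions of \eqref{sde} for $D\sigma,b\in L_d$, $d\ge3$. We answer two questions about coefficients that depend on $t$.

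The first question concerns the plane. Let $b=0$. Weak uniqueness holds if $d=1$, and also if $d=2$ and $a$ is independent of $t$ (see \cite{Kr69} and Exercises 7.3.3 and 7.3.4 of \cite{SV}). In any dimension it holds if $a$ is continuous in $x$ uniformly in $t$ (\cite{SV}) or is of class VMO in $x$ (\cite{Kr07}). For $a$ independent of $t$ one may allow a point of discontinuity (\cite{CEF}); further cases are found in \cite{Kr04}. Nadirashvili \cite{Na} showed that weak uniqueness fails for measurable $a$ if $d\ge3$, and Safonov \cite{Sa} refined his construction. To our knowledge, the remaining case, $d=2$ with $a=a(t,x)$, has been open.

The second question concerns the drift. Let $\sigma$ be the unit matrix $I$ and $b\in L_q(L_p)$. The natural range is given by the Ladyzhenskaya--Prodi--Serrin condition
\begin{equation}\label{lps}
d/p+2/q\le1 .
\end{equation}
Krylov and R\"ockner \cite{KR} treated the strict inequality. R\"ockner and Zhao \cite{RZ} treated the equality for $d\ge3$ and finite $p,q$. Outside \eqref{lps} there are examples of nonuniqueness (see \cite{Kr21b}, \cite{GG}). At the endpoint $(p,q)=(d,\infty)$ all results we know require something more, such as a small norm, continuity of $b$ as an $L_d$-valued function of $t$, or a condition on ${\rm div}\,b$. We refer to \cite{BFGM}, \cite{RZ}, and the recent account \cite{Kr26}. The question is whether the bound $\sup_t\|b(t,\cdot)\|_{L_d}<\infty$ alone suffices.

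Both answers are negative. Fix $\varepsilon\in(0,1/12]$. We write $B_R=\{x\in\bR^d:|x|<R\}$ and denote the coordinates of $x$ by $x^i$.

\begin{theorem}\label{thmB}
Let $d\ge2$ and $b=0$. There exist a compact set $C\subset(0,1)$ of Hausdorff dimension less than $\varepsilon$, a constant $N$, and a diagonal matrix $\sigma(t,x)$ with $I\le\sigma\le NI$ such that:

(i) $\sigma$ is infinitely differentiable outside $C\times\{0\}$, and $\sigma(t,\cdot)-I\in C_0^\infty(\bR^d)$ for every $t$;

(ii) $|D\sigma|\le N/|x|$, $\sup_t\|D\sigma(t,\cdot)\|_{L_d}\le N$, and $D\sigma\in L_q(L_p)$ whenever $d/p+2/q\ge1+\varepsilon$;

(iii) for every $x\in\bar B_1$ equation \eqref{sde} has two solutions $X,Y$ starting at $x$ with
$$
P(X^1_1\ge1)\ge1-\varepsilon,\quad P(Y^1_1\le-1)\ge1-\varepsilon .
$$
\end{theorem}

Properties (i) and (ii) appear to be new for $d\ge3$ as well. They give an exact criterion.

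\begin{corollary}\label{cor}
Let $d\ge2$, $b=0$, and $p,q\in[1,\infty]$. Weak uniqueness holds for all bounded uniformly nondegenerate $\sigma$ with $D\sigma\in L_q(L_p)$ if and only if \eqref{lps} holds and $(p,q)\ne(d,\infty)$.
\end{corollary}

\begin{theorem}\label{thmA}
Let $d\ge1$ and $\sigma=I$. There exist a compact set $C\subset(0,1)$ of Hausdorff dimension less than $\varepsilon$, a constant $N$, and a drift $b(t,x)$ such that:

(i) $b$ is infinitely differentiable outside $C\times\{0\}$, and $b(t,\cdot)\in C_0^\infty(\bR^d)$ for every $t$;

(ii) $|b|\le N/|x|$, $\sup_t\|b(t,\cdot)\|_{L_d}\le N$, and $b\in L_q(L_p)$ whenever $d/p+2/q\ge1+\varepsilon$;

(iii) assertion (iii) of Theorem \ref{thmB} holds.
\end{theorem}

These three results are proved in Section \ref{sec3}, on the basis of Section \ref{sec2}. Existence can also fail at the endpoint, as we show in Section \ref{sec4}.

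\begin{theorem}\label{thmN}
Let $d\ge1$ and $\sigma=I$. There exist a compact set $C\subset(0,1)$ of measure zero and a drift $b$ with property (i) of Theorem \ref{thmA} such that
$$
|b|\le N/|x|,\quad \sup_t\|b(t,\cdot)\|_{L_d}\le N,
$$
and \eqref{sde} has no solution on $[0,1]$ starting at a point of $\bar B_1$.
\end{theorem}

Our last theorem, proved in Section \ref{sec5}, concerns problem \eqref{pde}. The function spaces in it are taken over $(0,1)\times\bR^d$.

\begin{theorem}\label{thmP}
Take the coefficients constructed for Theorem \ref{thmB} or Theorem \ref{thmA}. There is $f\in C_0^\infty(\bR^d)$ with the following properties.

(i) Problem \eqref{pde} has two different bounded continuous solutions $u^\pm$. They are smooth outside $C\times\{0\}$, $Du^\pm\in L_2$, and $u^\pm\in W^{1,2}_p$ for $1\le p\le(d+2-\varepsilon)/2$. Each of them is a locally uniform limit of classical solutions of problems with smooth coefficients. These coefficients converge to $\sigma,b$ outside $C\times\{0\}$ and satisfy the bounds of the respective theorem uniformly.

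(ii) Problem \eqref{pde} has no solution in $W^{1,2}_p$ if $(d+2)/(2-\varepsilon)\le p<\infty$.
\end{theorem}

Since $\varepsilon$ is arbitrary, for every $p\in(1,\infty)$ other than $1+d/2$ there is a drift in $L_\infty(L_d)$ for which \eqref{pde} with $a=I$ is ill posed in $W^{1,2}_p$. Uniqueness fails in the energy class too. Thus the theory of \cite{Kr20} does not carry over to this class of drifts.

\begin{remark}
Each $b(t,\cdot)$ in Theorems \ref{thmA} and \ref{thmN} has the form $\ell^{-1}\hat b(\cdot/\ell)$ with $\hat b$ in a fixed bounded subset of $C_0^\infty(\bR^d)$. Hence $L_d$ may be replaced with a smaller space of the same scaling, for instance the Lorentz space $L_{d,1}$. The existence theorem of \cite{Kr21b} allows $\sup_t|b(t,\cdot)|\in L_d$. Theorem \ref{thmN} shows that the supremum cannot be moved outside the norm.
\end{remark}

\begin{remark}
By the Yamada--Watanabe theorem, pathwise uniqueness fails in Theorems \ref{thmB} and \ref{thmA}. The one-dimensional distributions of $X$ and $Y$ are different probability solutions of the same Fokker--Planck equation with the same initial value. The constants $N$ are large and depend on $\varepsilon$; we do not estimate them. Our drifts are not divergence free.
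\end{remark}

Theorems \ref{thmB} and \ref{thmA} share one mechanism. Regard the coefficients on a time interval as a coin, which sends a particle from near the origin to the right or to the left. We build a coin out of four copies of itself, taken at a smaller parabolic scale and run one after another. Between the copies we put smooth coefficients that record the outcomes in the position of the particle. The particle meets at most three copies, and the large coin shows their majority. A majority vote squares the probability of an error. Therefore a strong bias to either side survives the noise, and the infinite recursion does not choose between the two sides. Only one scale is active at any given time, which yields the bound in $L_\infty(L_d)$.

Majority voting as a protection against noise is due to von Neumann \cite{vN}. Making a solution depend on what is placed at the bottom of an infinite hierarchy of scales is the strategy of \cite{Na} and \cite{Sa}, where repeated homogenization in three space variables is used. The recent counterexample \cite{LST} to gradient estimates is also three-dimensional. Concatenating rescaled vector fields in time is familiar from transport equations, see \cite{De}.

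Below, $N$ and $c$ stand for positive constants that may vary from line to line. They may depend on all the parameters fixed before them, but never on the indices $n$ and $k$ that count scales.

\section{Auxiliary results}\label{sec2}

We write $e_1$ for the first basis vector and $\osc_{J}w=\sup_{s,t\in J}|w_t-w_s|$.

\begin{lemma}\label{confine}
Let $X$ solve \eqref{sde} on $J=[s,s']$, and let $\sigma=I$, $b=0$ for $t\in J$, $|x|\ge R$. Put $\omega=\osc_Jw$. Then almost surely, for all $t\in J$,

(i) $|X_t|\le\max(|X_s|,R)+\omega$;

(ii) if $|X_s|>R+\omega$, then $X_t=X_s+w_t-w_s$.
\end{lemma}

Proof. A continuous local martingale is constant on the intervals on which its quadratic variation is constant. Hence $X-w$ is constant on every interval on which $|X|>R$. For (i), apply this after the last time before $t$ at which $|X|\le R$, or after $s$ if there is no such time. For (ii), apply it up to the first such time. \qed

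\begin{definition}
A \emph{gate} of duration $\tau$ and radius $R$ is a pair $G=(\sigma,b)$ of smooth functions on $[0,\tau]\times\bR^d$ such that $\sigma$ is diagonal, $\sigma\ge I$, and $(\sigma-I,b)$ has compact support in $(0,\tau)\times B_R$. It is a \emph{drift gate} if $\sigma\equiv I$ and a \emph{diffusion gate} if $b\equiv0$. We write $G*G'$ for the coefficients obtained by running $G$ and then $G'$.
\end{definition}

In each argument all gates are of the same one of these two kinds, and for diffusion gates we assume $d\ge2$. For a gate, equation \eqref{sde} is uniquely solvable, and $P_x$ denotes the law of the solution starting at $x$. If some coefficients coincide on $[s,s+\tau]$ with a shifted gate, then for any solution $X$ the conditional law of $X_{s+\cdot}$ on $[0,\tau]$, given $\cF_s$, is $P_{X_s}$.

The next lemma says that gates can move a particle almost deterministically. It is essential that the radius is independent of $g$ and $\rho$.

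\begin{lemma}\label{smooth}
For $\eta\in(0,1)$ there is $R=R(d,\eta)\ge6$ with the following property. Let $g:\bR\to[-5,5]$ be smooth and nondecreasing, and let $\rho\in(0,1)$. Then for every sufficiently small $\tau$ there is a gate of the chosen kind, of duration $\tau$ and radius $R$, such that
$$
P_x\big(|X_\tau-g(x^1)e_1|\ge\rho\big)\le\eta\quad\text{for }|x|\le5 .
$$
For drift gates one can take $R=6$.
\end{lemma}

Proof. We use the notation $Y_t=X_{\tau t}$, $W_t=\tau^{-1/2}w_{\tau t}$, $t\in[0,1]$.

\emph{Drift gates}. For $s\in[0,1)$ the map $\Phi_s(x)=(1-s)x+sg(x^1)e_1$ is a diffeomorphism of $\bR^d$, because $g'\ge0$. It takes $\bar B_5$ into itself. Choose a smooth function $s:[0,1]\to[0,1)$, constant near the end points, with $s(0)=0$ and $1-s(1)\le\rho/20$. Take $\zeta\in C_0^\infty(B_6)$ equal to $1$ on $\bar B_5$ and set
$$
v(t,\cdot)=\zeta\,\big(\partial_t\Phi_{s(t)}\big)\circ\Phi_{s(t)}^{-1},\quad b(t,x)=\tau^{-1}v(t/\tau,x).
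$$
For $|x|\le5$ the curve $\Phi_{s(t)}(x)$ is a trajectory of $v$, and it ends within $\rho/2$ of $g(x^1)e_1$. Also $dY=v(t,Y)\,dt+\sqrt\tau\,dW$. By Gronwall's inequality
$$
|Y_1-\Phi_{s(1)}(x)|\le N\sqrt\tau\max_{t\le1}|W_t|,
$$
with $N$ independent of $\tau$ and $x$. This proves the assertion.

\emph{Diffusion gates}. Put $Q=[-6,6]^d$, $\eta'=\eta/(3d+3)$, $K=6+12/\eta'$, and $R=\sqrt d\,(K+1)$. Fix $i$ and a smooth function $F$, independent of $x^i$, with $|F|\le6$ on $Q$. Let $A(x)$ be the point obtained from $x$ by replacing $x^i$ with $F(x)$. We claim that, for any $\rho'>0$ and all small $\tau$, some diffusion gate of duration $\tau$ and radius $R$ satisfies
\begin{equation}\label{assign}
P_x\big(|X_\tau-A(x)|\ge\rho'\big)\le3\eta',\quad x\in Q .
\end{equation}

Take $\zeta\in C_0^\infty(B_R)$ equal to $1$ on $[-K,K]^d$ and a nonnegative $\theta\in C_0^\infty(0,1)$. Set
$$
\phi(x)=\zeta(x)\big(x^i-F(x)\big),\quad
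\sigma^{ii}(t,x)=\big(1+\tau^{-1}\theta^2(t/\tau)\phi^2(x)\big)^{1/2},
$$
and $\sigma^{jj}=1$ for $j\ne i$. Then
$$
dY^i=\big(\tau+\theta^2\phi^2(Y)\big)^{1/2}dW^i,\quad dY^j=\sqrt\tau\,dW^j\quad(j\ne i).
$$
Let $Z$ solve this system with $\tau=0$ and $Z_0=x$. The two sets of coefficients differ by at most $\sqrt\tau$, and $|\phi|$ is Lipschitz. Hence $E|Y_1-Z_1|^2\le N\tau$, with $N$ independent of $\tau$ and $x$.

Only the $i$th coordinate of $Z$ moves. Let $\chi=\pm1$ be the sign of $x^i-F(x)$ (either one if this difference is zero), and put
$$
M_t=\exp\Big(\chi\int_0^t\theta\,dW^i-\frac12\int_0^t\theta^2ds\Big).
$$
Until $M$ reaches $1/\eta'$ we have
$$
Z^i_t=F(x)+\big(x^i-F(x)\big)M_t .
$$
Indeed, up to that time the right-hand side lies in $[-K,K]$, where $\zeta=1$, and so it solves the equation. By the maximal inequality, $M$ reaches $1/\eta'$ with probability at most $\eta'$. Since $EM_1^{1/2}=\exp(-\frac18\int_0^1\theta^2dt)$, we can choose $\theta$ so that $P(12M_1\ge\rho'/2)\le\eta'$. After that, $P(|Y_1-Z_1|\ge\rho'/2)\le\eta'$ for all small $\tau$. This gives \eqref{assign}.

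Now perform successively the $d+1$ substitutions
$$
x^2:=g(x^1),\quad x^1:=x^2,\quad x^2:=0,\ \dots,\ x^d:=0 .
$$
This is the only place where we need $d\ge2$. Their composition is $x\mapsto g(x^1)e_1$. Each of them takes $[-5,5]^d$ into itself and is Lipschitz on $Q$. Concatenate the corresponding gates, each of duration $\tau/(d+1)$. Take $\rho'$ so small that the accumulated error stays below $\rho$ at each step; then the particle starts each step in $Q$. By \eqref{assign} and the Markov property, the exceptional probability is at most $3(d+1)\eta'=\eta$. \qed

We use the noise to pass from smooth functions to step functions.

\begin{lemma}\label{step}
Take $\eta$ and $R$ from Lemma \ref{smooth}. Let $g:\bR\to[-5,5]$ be a nondecreasing function with finitely many values, let $\rho\in(0,1)$, and let $0<\tau\le\eta\rho^2/(2d)$. Then there is a gate of duration $\tau$ and radius $R$ such that, for $|x|\le4$, the following holds with $P_x$-probability at least $1-2\eta$:
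\begin{equation}\label{works}
|X_\tau-g(y)e_1|<\rho\quad\text{for some $y\in\bR$ with }|y-x^1|<\rho .
\end{equation}
\end{lemma}

Proof. By mollifying $g$ we get a smooth nondecreasing $\tilde g$ with values in $[-5,5]$ that equals $g$ outside a set $\Gamma$ of measure at most $\eta\sqrt\tau/2$. Lemma \ref{smooth} gives a gate for $\tilde g$ of some duration $\tau'\le\tau/2$. Precede it with the coefficients $(I,0)$ on $[0,t]$, where $t=\tau-\tau'$. Then $X_t=x+w_t$, and
$$
P(|w_t|\ge\rho)\le d\tau/\rho^2\le\eta/2,\quad
P(X^1_t\in\Gamma)\le|\Gamma|(\pi\tau)^{-1/2}\le\eta/2 .
$$
Outside these two events $|X_t|\le5$ and $\tilde g(X^1_t)=g(X^1_t)$. It remains to take $y=X^1_t$. \qed

We call this a \emph{gate for} $g$. We say that it \emph{fails} if the particle starts it at a point $x$ with $|x|\le4$ and \eqref{works} does not hold.

Next comes the self-similar construction. For coefficients $G=(\sigma,b)$ on $[0,T]$ and $r>0$ define coefficients on $[0,r^2T]$ by
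$$
G^{(r)}(t,x)=\big(\sigma(t/r^2,x/r),\ r^{-1}b(t/r^2,x/r)\big).
$$
A process $X_t$ is a solution for $G$ if and only if $rX_{t/r^2}$ is a solution for $G^{(r)}$.

Fix an integer $m\ge2$ and numbers $r,T\in(0,1)$ with $mr^2<1$. Fix gates $G_0,\dots,G_m$ of radius $R$ and duration
\begin{equation}\label{tau}
\tau=(1-mr^2)T/(m+1).
\end{equation}
For coefficients $G$ on $[0,T]$ put
$$
\cA G=G_0*G^{(r)}*G_1*G^{(r)}*\cdots*G^{(r)}*G_m .
$$
These coefficients are again defined on $[0,T]$. The $k$th copy of $G^{(r)}$, $k=1,\dots,m$, occupies $[s_k,s_k']$, where
$$
s_k=k\tau+(k-1)r^2T,\quad s_k'=s_k+r^2T .
$$
With $s_0'=0$ and $s_{m+1}=T$, the gate $G_k$ occupies $[s_k',s_{k+1}]$. Introduce
$$
C_0=[0,T],\quad C_{n+1}=\bigcup_{k=1}^m(s_k+r^2C_n),\quad C=\bigcap_nC_n .
$$
The set $C_n$ consists of $m^n$ intervals of length $r^{2n}T$, and $C_{n+1}$ lies in the interior of $C_n$. Hence $C$ has measure zero and Hausdorff dimension at most $\ln m/\ln r^{-2}$.

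For $t\notin C_n$ the value of $\cA^nG$ is independent of $G$ and equals that of $\cA^{n+1}G$. This defines limit coefficients $G^\infty$ for $t\notin C$, and we put $G^\infty=(I,0)$ for $t\in C$. Then $\cA G^\infty=G^\infty$. Let
$$
\ell(t)=r^k\ \text{ on }C_k\setminus C_{k+1},\quad \ell=0\ \text{ on }C,\quad \ell_n=\max(\ell,r^n).
$$

\begin{lemma}\label{bounds}
Let $G$ be a gate of duration $T$ and radius $R$.

(i) $\cA^nG$ is a gate of duration $T$ and radius $R$. It differs from $G^\infty$ only in $C_n\times B_{Rr^n}$. In particular, $G^\infty$ is smooth outside $C\times\{0\}$.

(ii) For $(\sigma,b)=\cA^nG$ and $j,l\ge0$ we have
\begin{equation}\label{der}
|\partial_t^lD^j(\sigma-I)|+\ell_n|\partial_t^lD^jb|\le N_{j,l}\,\ell_n^{-j-2l}\,1_{|x|<R\ell_n}.
\end{equation}
The same holds for $G^\infty$ and $t\notin C$, with $\ell$ in place of $\ell_n$.

(iii) For $\cA^nG$ and for $G^\infty$ the function $H=|D\sigma|+|b|$ satisfies $H\le N/|x|$ and $\sup_t\|H(t,\cdot)\|_{L_d}\le N$. If $mr^\varepsilon<1$ and $d/p+2/q\ge1+\varepsilon$, then $\|H\|_{L_q(L_p)}\le N$.
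\end{lemma}

Proof. On each component of $C_k\setminus C_{k+1}$, $k<n$, the coefficients $\cA^nG$ are a time shift of one of the $G_j^{(r^k)}$. On each component of $C_n$ they are a time shift of $G^{(r^n)}$. The description of $G^\infty$ is the same, with all $k\ge0$. This proves (i) and (ii).

By \eqref{der} we have $H\le N/|x|$ and $\|H(t,\cdot)\|_{L_p}\le N\ell_n^{d/p-1}$. This is bounded if $p\le d$, which settles the case $q=\infty$. For $q<\infty$ we use $|C_k|=(mr^2)^kT$ and obtain
$$
\|H\|^q_{L_q(L_p)}\le N\sum_km^kr^{kq(d/p+2/q-1)}\le N\sum_k(mr^\varepsilon)^k .
$$
The same estimates apply to $G^\infty$. \qed

\section{Proof of Theorems \ref{thmB} and \ref{thmA}}\label{sec3}

We use diffusion gates for Theorem \ref{thmB} and drift gates for Theorem \ref{thmA}. The parameters are chosen in the following order. Put $m=4$ and $\eta=\varepsilon/22$, and take $R=R(d,\eta)$. Choose $r$ with
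$$
Rr\le1/8,\quad 4r^\varepsilon<1,
$$
and put $\rho=r/4$. Finally, choose $T>0$ with
\begin{equation}\label{T}
T\le\eta\rho^2/(2d),\quad P(\omega\ge1/8)\le\eta,\quad\text{where }\omega=\osc_{[0,T]}w .
\end{equation}
Define $\tau$ by \eqref{tau}. Lemma \ref{step} is applicable with both durations $\tau$ and $T$.

Let $h$ be a nondecreasing function with values in $\{\pm1,\pm2,\pm3\}$ such that $h(y)=j$ whenever $j$ is one of these values and $|y-j|<1/2$, and
$$
h=-1\ \text{ on }[-1/2,0),\quad h=1\ \text{ on }[0,1/2].
$$
Let $G_0$ be a gate for $g\equiv0$. For $k=1,\dots,4$ let $G_k$ be a gate for $h+\nu_k$, where
$$
(\nu_1,\nu_2,\nu_3,\nu_4)=(-1,2,-1,0).
$$
All five gates have duration $\tau$. They define $\cA$ and $G^\infty$.

Let $\kappa=\pm1$. We say that a gate of duration $T$ and radius $R$ \emph{has sign} $\kappa$ if
$$
P_x(\kappa X^1_T\ge1/2)\ge1-\varepsilon\quad\text{for all }|x|\le1 .
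$$

\begin{lemma}\label{majority}
If $G$ has sign $\kappa$, then so does $\cA G$.
\end{lemma}

Proof. Let $X$ be the solution for $\cA G$ starting in $\bar B_1$. Say that the $k$th copy of $G^{(r)}$ \emph{errs} if $|X_{s_k}|\le r$ and $\kappa X^1_{s_k'}<r/2$. By scaling, the conditional probability of this event given $\cF_{s_k}$ is at most $\varepsilon$. Hence two or more of the four copies err with probability at most $6\varepsilon^2$.

Let $\Omega'$ be the event that $\omega<1/8$, none of the five gates $G_k$ fails, and at most one copy errs. Its complement has probability at most
$$
\eta+10\eta+6\varepsilon^2\le\varepsilon .
$$
It suffices to show that $\kappa X^1_T\ge1/2$ on $\Omega'$.

On $\Omega'$ we find, successively, integers $n_1,\dots,n_5$ such that
\begin{equation}\label{sites}
|X_{s_k}-n_ke_1|<\rho,\quad|n_k|\le3 .
\end{equation}
Since $G_0$ does not fail, we can take $n_1=0$. Suppose that \eqref{sites} holds for some $k\le4$. Recall that $G^{(r)}$ has radius $Rr\le1/8$.

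If $n_k\ne0$, then by Lemma \ref{confine}(ii) we have $|X_{s_k'}-n_ke_1|<\rho+1/8$. Thus $|X_{s_k'}|\le4$. The number $y$ in \eqref{works} for $G_k$ satisfies $|y-n_k|<2\rho+1/8<1/2$, so that $h(y)=n_k$. We take
$$
n_{k+1}=n_k+\nu_k .
$$

If $n_k=0$, then by Lemma \ref{confine}(i) we have $|X_{s_k'}|\le1/4$. Hence $|y|<1/2$ and $h(y)=\pm1$. We call $h(y)$ the \emph{vote} of the $k$th copy and take
$$
n_{k+1}=h(y)+\nu_k .
$$
If this copy does not err, then $\kappa y>r/2-\rho>0$, and its vote is $\kappa$.

These two rules leave the following possibilities, where $\iota=\pm1$:
$$
\begin{array}{c|c}
\text{successive votes}&(n_1,n_2,n_3,n_4,n_5)\\ \hline
1,\ 1&(0,\,0,\,3,\,2,\,2)\\
1,\ -1,\ \iota&(0,\,0,\,1,\,0,\,\iota)\\
-1,\ 1,\ \iota&(0,\,-2,\,0,\,0,\,\iota)\\
-1,\ -1&(0,\,-2,\,0,\,-2,\,-2)
\end{array}
$$
In particular, $|n_k|\le3$ at every step, so that the induction goes through. On $\Omega'$ at most one vote differs from $\kappa$, and the table shows that $\kappa n_5\ge1$. Since $s_5=T$, we get $\kappa X^1_T\ge1-\rho\ge1/2$. \qed

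\medskip
{\bf Proof of Theorems \ref{thmB} and \ref{thmA}}.
Let $G^\pm$ be gates of duration $T$ for $g\equiv\pm1$. They have signs $\pm1$. By Lemma \ref{majority}, the gates
$$
G^{n,\pm}=\cA^nG^\pm
$$
also have signs $\pm1$, for every $n$. Fix $x\in\bar B_1$ and let $P^{n,\pm}$ be the laws on $C([0,T],\bR^d)$ of the corresponding solutions starting at $x$.

By \eqref{der}, the diffusion coefficients of $G^{n,\pm}$ and $G^\infty$ are uniformly bounded, and their drifts are bounded by $N/\ell(t)$. Since $4r<1$,
$$
\int_0^T\frac{dt}{\ell(t)}\le T\sum_k(4r)^k<\infty .
$$
Hence both sequences $P^{n,\pm}$ are tight. Let $P^\pm$ be weak limits along subsequences.

We check that $P^\pm$ solve the martingale problem for $G^\infty$. Let $L^{n,\pm}$ and $L$ be the operators $\frac12a^{ij}D_{ij}+b^iD_i$ of $G^{n,\pm}$ and $G^\infty$. For $\varphi\in C_0^\infty(\bR^d)$, Lemma \ref{bounds}(i) gives
$$
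\int_0^T\sup_x|(L^{n,\pm}-L)\varphi|\,dt\le N\int_{C_n}\frac{dt}{\ell(t)}\to0 .
$$
For every $s$ the function $L\varphi(s,\cdot)$ is continuous, and it is bounded by $N/\ell(s)$. By dominated convergence,
$$
\varphi(X_t)-\int_0^tL\varphi(s,X_s)\,ds
$$
is a bounded continuous function of the path $X$. We may therefore pass to the limit in the martingale identities, and this process is a $P^\pm$-martingale. As usual (see Section 4.5 of \cite{SV}), $P^\pm$ are then laws of solutions of \eqref{sde}, with
$$
w_t=\int_0^t\sigma^{-1}(s,X_s)\,\big(dX_s-b(s,X_s)\,ds\big).
$$
The sets $\{\pm X^1_T\ge1/2\}$ are closed in the space of paths. Consequently
$$
P^\pm(\pm X^1_T\ge1/2)\ge1-\varepsilon .
$$

Finally, replace $G^\infty$ with $(G^\infty)^{(\lambda)}$ and $C$ with $\lambda^2C$, where $\lambda=T^{-1/2}\ge2$. The time interval becomes $[0,1]$, and we obtain assertion (iii) of both theorems. Assertions (i) and (ii) follow from the construction and Lemma \ref{bounds}. The dimension of $C$ is at most $\ln4/\ln r^{-2}<\varepsilon$. \qed

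\medskip
{\bf Proof of Corollary \ref{cor}}.
The necessity follows from Theorem \ref{thmB}. For the sufficiency, extend $a$ by $I$ for $t\notin[0,1]$. By the Poincar\'e and H\"older inequalities, for any ball $B$ of radius $\delta$,
\begin{multline*}
\delta^{-2d-2}\int_t^{t+\delta^2}\!\!\int_B\int_B|a(s,y)-a(s,z)|\,dy\,dz\,ds\\
\le N\delta^{1-d/p-2/q}\,\|1_{(t,t+\delta^2)}Da\|_{L_q(L_p)} .
\end{multline*}
Under our assumptions the right-hand side tends to zero as $\delta\downarrow0$, uniformly in $t$. This is the VMO condition of \cite{Kr07}. By Theorem 2.1 of that paper, the equation $\partial_tu+\frac12a^{ij}D_{ij}u=F$ with zero terminal data is then solvable in $W^{1,2}_{d+1}$ for each $F\in L_{d+1}$. It\^o's formula for functions in $W^{1,2}_{d+1}$ shows that $E\int_s^1F(t,X_t)\,dt$ is determined by the starting point $(s,X_s)$. Weak uniqueness now follows from Theorem 6.2.3 of \cite{SV}. \qed

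\section{Proof of Theorem \ref{thmN}}\label{sec4}

We use drift gates, for which $R=6$ regardless of $\eta$. Put
$$
m=1000,\quad r=1/100,\quad\rho=r/4,\quad\eta=\frac1{8(2m+3)} .
$$
Choose $T$ as in \eqref{T} and $\tau$ as in \eqref{tau}. Let $G_0$ be a gate for $g\equiv2$, and let $G_1,\dots,G_m$ be gates for $g\equiv0$. Write $G^\infty=(I,b)$. By Lemma \ref{bounds}, the drift $b$ has the required regularity and satisfies the required bounds.

In this section a solution on $[0,T]$ may have a random initial value. Put
$$
V=\int_0^T|b(t,X_t)|\,dt .
$$
For $M>0$ consider the statement
\begin{equation}\label{SM}
\text{for every solution,}\quad P(V<M\mid\cF_0)\le1/4\ \text{ a.s. on }\{|X_0|\le1\}.
\end{equation}
We prove it for $M=1/2$ and then show that it implies the same statement for $2M$. It follows that a solution starting in $\bar B_1$ would have $V=\infty$ with probability at least $3/4$, which contradicts the definition of a solution. Rescaling to $[0,1]$ as in Section \ref{sec3} then proves the theorem.

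Take a solution. Let $\Omega'$ be the event that $\omega<1/8$ and none of $G_0,\dots,G_m$ fails. Then
$$
P(\Omega'\mid\cF_0)\ge1-(2m+3)\eta=7/8 .
$$
On $\Omega'\cap\{|X_0|\le1\}$ we have $|X_{s_1}-2e_1|<\rho$. Therefore
$$
V\ge|X_{s_1}-X_0|-\omega>1/2,
$$
which gives \eqref{SM} for $M=1/2$. On each $[s_k,s_k']$ the drift vanishes for $|x|\ge Rr$. By Lemma \ref{confine}(i) and induction, on the same event the particle starts each gate $G_k$ in $\bar B_4$, and
\begin{equation}\label{enter}
|X_{s_k}|<\rho<r,\quad k=2,\dots,m .
\end{equation}

Now assume \eqref{SM} for some $M$. Put $V_k=\int_{s_k}^{s_k'}|b(t,X_t)|\,dt$. Since $\cA G^\infty=G^\infty$, the process $r^{-1}X_{s_k+r^2t}$, $t\in[0,T]$, is again a solution, relative to the filtration $\cF_{s_k+r^2t}$. For it, $V_k/r$ plays the role of $V$. Thus the event
$$
E_k=\{|X_{s_k}|\le r,\ V_k<rM\}\in\cF_{s_k'}
$$
satisfies $P(E_k\mid\cF_{s_k})\le1/4$. If $Z$ is the number of events $E_k$ that occur, then $E[Z(Z-1)\mid\cF_0]\le m^2/16$. Hence
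$$
P(Z\ge750\mid\cF_0)\le\frac{62500}{750\cdot749}<\frac18 .
$$
On $\Omega'\cap\{|X_0|\le1,\ Z\le749\}$, relation \eqref{enter} shows that $V_k\ge rM$ for at least $250$ values of $k$. There $V\ge250\,rM>2M$. This proves \eqref{SM} for $2M$. \qed

\section{Proof of Theorem \ref{thmP}}\label{sec5}

We return to the notation of Section \ref{sec3} and work on $[0,T]$, before the final rescaling. Choose $f\in C_0^\infty(B_{R+2})$ with $0\le f\le1$ such that $f=0$ for $x^1\le0$ and $f=1$ for $x^1\ge1/2$, $|x|\le R+1$. Let
$$
u^{n,\pm}(t,x)=E_{t,x}f(X_T)
$$
be the bounded classical solutions of the Cauchy problem with coefficients $G^{n,\pm}$. These gates have signs $\pm1$. Together with Lemma \ref{confine}(i), this gives
\begin{equation}\label{gap}
u^{n,+}(0,x)\ge1-\varepsilon-\eta,\quad u^{n,-}(0,x)\le\varepsilon,\quad|x|\le1 .
\end{equation}
By Lemma \ref{confine}(ii) we also have $0\le u^{n,\pm}(t,x)\le Ne^{-|x|}$. Put
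$$
\varrho(t,x)=1\wedge\big(|x|+\dist(t,C)^{1/2}\big).
$$

\begin{lemma}\label{compact}
The functions $u^{n,\pm}$ are equicontinuous at every point, and
\begin{equation}\label{uder}
|\partial_t^lD^ju^{n,\pm}|\le N_{j,l}\,\varrho^{-j-2l}e^{-|x|},\quad j,l\ge0 .
\end{equation}
\end{lemma}

Proof. For $t\ge T-\tau$ the functions $u^{n,\pm}$, $n\ge1$, do not depend on $n$, and \eqref{uder} is standard. Let $t\le T-\tau$. Each component of $C_k$ meets $C$, so that $\dist(t,C)\le\ell_n^2(t)$. Hence $\varrho\le(R+1)\ell_n$ wherever the right-hand side of \eqref{der} is nonzero. We may therefore replace $\ell_n$ with $\varrho$ in \eqref{der} and drop the indicator.

Put $\delta=c\varrho(t,x)$ with a small fixed $c$. In the cylinder $[t,t+\delta^2]\times(x+B_\delta)$ we have $\varrho\ge\varrho(t,x)/2$. After this cylinder is scaled to unit size, the coefficients and all their derivatives are bounded independently of $n,t,x$. The interior Schauder estimates (see Chapter IV of \cite{LSU}) now give \eqref{uder}.

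It remains to prove the equicontinuity at the points of $C\times\{0\}$. Let $J'\subset J$ be components of $C_{k+1}$ and $C_k$, where $k<n$, and put
$$
Q=J\times\bar B_{(R+2)r^k},\quad Q'=J'\times\bar B_{(R+2)r^{k+1}} .
$$
We claim that every classical solution $u$ in $Q$ of the equation with coefficients $G^{n,\pm}$ satisfies
\begin{equation}\label{osc}
\osc_{Q'}u\le(1-c)\osc_Qu .
\end{equation}
By scaling we may assume that $k=0$. By Lemma \ref{confine}(i), a particle starting in $Q'$ stays in $\bar B_{R+1}$ until the time $T-\tau$ with probability at least $1/2$. After that time it is driven by the fixed gate $G_4$. The transition density of $G_4$, killed on leaving $B_{R+2}$, is continuous and positive on $\bar B_{R+1}\times\bar B_1$. Thus every nonnegative solution $v$ in $Q$ satisfies
$$
\inf_{Q'}v\ge c\int_{B_1}v(T,y)\,dy .
$$
Applying this to $u-\inf_Qu$ and $\sup_Qu-u$ and adding the results, we get \eqref{osc}.

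Every point of $C\times\{0\}$ is interior to one of the cylinders $Q$ for each $k$. By iterating \eqref{osc}, the oscillation of $u^{n,\pm}$ over this cylinder is at most $(1-c)^k$ for $n\ge k$. This proves the equicontinuity. \qed

\medskip
{\bf Proof of Theorem \ref{thmP}}.
(i) By Lemma \ref{compact}, subsequences of $u^{n,\pm}$ converge locally uniformly to bounded continuous functions $u^\pm$. Outside $C\times\{0\}$ all derivatives converge too, and $u^\pm$ solve the equation there by Lemma \ref{bounds}(i). By \eqref{gap}, $u^+\ne u^-$.

The set $\{\varrho<r^k\}$ has measure at most $N4^kr^{(d+2)k}$. Hence, for $1\le p\le(d+2-\varepsilon)/2$,
$$
\int_0^T\!\!\int_{\bR^d}\varrho^{-2p}e^{-|x|}\,dx\,dt\le N\sum_k4^kr^{(d+2-2p)k}\le N\sum_k(4r^\varepsilon)^k<\infty .
$$
By \eqref{uder} and dominated convergence, the subsequences converge in $W^{1,2}_p$. The case $p=1$ of this integral bound, combined with \eqref{uder}, also gives $Du^\pm\in L_2$. The bounds for the approximating coefficients are contained in Lemma \ref{bounds}.

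(ii) Suppose that $u\in W^{1,2}_p$ is a solution, where $2-(d+2)/p\ge\varepsilon$. By the embedding theorem $u$ is bounded and
$$
|u(t,x)-u(s,y)|\le N\big(|x-y|+|t-s|^{1/2}\big)^\varepsilon .
$$
By interior regularity, $u$ is smooth for $t\in(0,T)\setminus C$. Let $X$ be any solution of \eqref{sde} starting at $0$, and put $\psi(t)=Eu(t,X_t)$. This function is continuous. By It\^o's formula it is constant on each component of $[0,T]\setminus C_n$.

Let $[s,s']$ be a component of $C_n$. Then
$$
\int_s^{s'}\frac{dt}{\ell(t)}\le T\sum_{k\ge n}4^{k-n}r^k\le Nr^n .
$$
Hence $E|X_{s'}-X_s|\le Nr^n$ and $|\psi(s')-\psi(s)|\le Nr^{n\varepsilon}$. Summing over the $4^n$ components, we find
$$
|\psi(T)-\psi(0)|\le N(4r^\varepsilon)^n\to0 .
$$
Thus $Ef(X_T)=u(0,0)$ for every solution $X$ starting at $0$. However, by \eqref{gap} and weak convergence, this expectation is at least $1-\varepsilon-\eta$ under $P^+$ and at most $\varepsilon$ under $P^-$. This contradiction proves (ii). \qed

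\end{document}
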